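\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{dfn}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title[Motives without indecomposable summands]
{Chow motives without indecomposable summands and the Krull-Schmidt principle}
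\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Krull-Schmidt principle fails for Chow motives with finite coefficients.

Over a suitable extension of any field of characteristic zero we construct a product of two Ch\^atelet surfaces whose motive, with $\Z/2\Z$- or with $\Z$-coefficients, is not a finite direct sum of indecomposable motives. It has a non-zero direct summand which has no indecomposable direct summand at all.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the existence of decompositions of Chow motives into indecomposable summands.

Most applications of motivic decompositions rest on the Krull-Schmidt principle. Vishik established it for the integral motives of quadrics \cite{Vi1}, and Chernousov and Merkurjev for projective homogeneous varieties and suitable local coefficient rings \cite{ChM}. For finite coefficient rings Karpenko extended it to all geometrically split varieties satisfying Rost nilpotence \cite[Cor.~2.6]{Ka}. Outside the geometrically split case, Vishik proved it for torsion motives of surfaces over an algebraically closed field of characteristic zero \cite[Thm.~4.10]{Vi3}. With rational coefficients it is expected for all motives, see \cite[\S2]{Go}.

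With integral coefficients there are counterexamples, see \cite[Example~9.4]{ChM}, \cite[Cor.~2.7]{CPSZ} and the recent work of Lin, Sechin, and Shinder \cite{LSS}. They concern the uniqueness of a decomposition, and they disappear modulo a prime.

To our knowledge, the following questions have remained open. Does the Krull-Schmidt principle hold for all Chow motives with finite coefficients? Is every Chow motive with finite or integral coefficients at least a finite direct sum of indecomposable motives?

We answer both questions in the negative. An example is the product $X$ of the Ch\^atelet surfaces
$$x^2+4y^2=t\bigl((t-1)^2-2\eps^2\bigr)\quad\text{and}\quad x^2+4y^2=t\bigl((t-1)^2+8\eps^2\bigr)$$
over a suitable extension of $\mathbb{Q}(\eps)$. For every coefficient ring in which $2$ is not invertible, the motive of $X$ has a non-zero direct summand $P$ all of whose non-zero direct summands are decomposable (Theorem~\ref{main}). With $\Z$- or $\Z/2\Z$-coefficients the motive of $X$ itself has no decomposition into indecomposable motives (Corollary~\ref{whole}). We do not treat odd primes or algebraically closed base fields.

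The motive $P$ is defined in Section~\ref{secP}. It vanishes over a quadratic extension, so that $X$ violates Rost nilpotence, as it must by Karpenko's theorem. (See \cite{Ku} for recent positive results on Rost nilpotence, and \cite{Ot} for a non-zero homologically trivial integral projector.) This vanishing does not by itself decompose $P$. Our main task is to construct a connected family of projectors on $P$ which contains both $0$ and the identity. Its generic member splits every non-zero summand of $P$ defined over the base field, and this can be repeated indefinitely.

Section~\ref{secglue} contains the geometric input. We show that certain rational functions on curves, given over two different extensions of a field, belong to one geometrically irreducible family. In Section~\ref{secKS} we turn these functions into correspondences and prove the theorem.

Several ingredients have earlier sources. Computing modulo transfers from a quadratic extension is familiar from real algebraic geometry and is related to Vishik's isotropic motives \cite{Vi2}. The description of zero-cycles on conic bundles goes back to Bloch, Colliot-Th\'el\`ene, and Sansuc (\cite{Bl}, \cite{CTS}, \cite{CT}). Picard lattices were used to study motives of geometrically rational surfaces by Gille \cite{Gi}. The idea of attaching auxiliary components to curves in order to place them in one irreducible family is used as in the work of Koll\'ar and Tian \cite{KT}.

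\section{Chow motives and transfers}

All fields have characteristic $0$. We use covariant Chow motives as in \cite{EKM}, with integral coefficients unless stated otherwise. A finite direct sum decomposition is {\it complete} if its terms are indecomposable. The {\it Krull-Schmidt principle} holds for a motive if each of its decompositions can be refined to a complete one, and the complete decomposition is unique up to isomorphism and order.

The {\it reduced motive} of a smooth projective surface $T$ with a rational point $o$ is given by the projector $\Delta_T-T\times o-o\times T$. This projector is equal to its transpose. Morphisms of motives of smooth projective varieties act contravariantly on Brauer groups. The above projector acts by subtracting the value at $o$.

We need the following form of Rost's lemma.

\begin{lemma}\label{rost}
Let $X$ and $V$ be smooth projective geometrically integral varieties over a field $E$, let $P$ be a direct summand of $M(X)$, and let $h\in\End(P)$ vanish over $E(V)$. Then $h$ vanishes over every field over which $V$ has a point. Moreover, there is $n\geq1$ such that $h^n\circ\varphi=0$ for every morphism $\varphi\colon P\otimes M(V)\to P$ over every extension of $E$.
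\end{lemma}

\begin{proof}
The first claim follows by specialization. By \cite[Thm.~67.1]{EKM}, a correspondence $h$ which acts as zero on $\CH(X_{E(w)})$ for all points $w$ of a variety $W$ satisfies $h^{\dim W+1}\circ\CH(W\times X)=0$. Take $W=X\times V$.
\end{proof}

We now fix the base field. Given a field $F$, choose an extension $\kappa/F$ and $a,c\in\kappa^\times$ such that, with $c'=ac$,
\begin{equation}\label{kappa}
\begin{gathered}
[\kappa(\sqrt a,\sqrt c):\kappa]=4,\qquad a+8\in\kappa^{\times2},\\
(a,-1)=0,\qquad (a,\sqrt c)=0,\qquad (a,\sqrt{c'})=0.
\end{gathered}
\end{equation}
The quaternion symbols are taken over $\kappa$, $\kappa(\sqrt c)$ and $\kappa(\sqrt{c'})$ respectively. For example, take independent variables $w,c$ and put $a=w^2-8$. Then pass to the function field of the product of the conic of the first symbol and the Weil restrictions of the conics of the other two. For $F=\mathbb{Q}$ one can start with $a=-4$, $c=2$ instead. Put
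$$k=\kappa((\eps)),\qquad L=k(\sqrt a),\qquad C=k(\sqrt c),\qquad C'=k(\sqrt{c'}).$$
Tensor products of fields are taken over $k$, and a bar denotes the conjugation of $C/k$.

\begin{dfn}
A cycle class, or a morphism of motives, over an extension $E/k$ is {\it induced} if it is a transfer from $E\otimes L$. We write $\equiv$ for equality modulo induced morphisms. A point of a $k$-scheme is {\it negligible} if $a$ is a square in its residue field. A cycle is {\it negligible} if the generic points of its components are.
\end{dfn}

A negligible cycle is the push-forward of a cycle over $L$, so its class is induced. By the projection formula the induced morphisms form a tensor ideal. This ideal contains $2$ and is stable under transposition and field extensions.

\section{A torsion motive of two Ch\^atelet surfaces}\label{secP}

Put $q=1+\eps\sqrt c$ and $f(t)=t(t-q)(t-\bar q)$. Let $S\to\PP^1_k$ be the standard smooth projective conic bundle
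$$x^2-ay^2=f(t)z^2.$$
Its singular fibres lie over $\Theta=\{0,\infty,q,\bar q\}$, and their components are negligible. Hence the symbol $\alpha=(a,t-q)$ belongs to $\Br(S_C)$.

Let $s\in S(k)$ be the singular point of the fibre $t=0$, and let $N$ be the reduced motive of $(S,s)$. We have $\alpha(s)=(a,-q)=0$, since $q$ is a square in $C$. Replacing $c$ by $c'$ we obtain $S'$, $s'$, $N'$, $\alpha'$. Every statement about $S$ has a counterpart for $S'$, with $C$ and $C'$ interchanged. Put $X=S\times S'$.

\begin{lemma}\label{detect}
Let $W$ be a connected smooth projective variety over an extension of $k$, and let $h\colon M(W)\to N$ be a morphism. If $h^*\alpha=0$ in $\Br(W_C)$, then $h\equiv0$. In particular, $\id_N\equiv0$ over $C'$.
\end{lemma}

\begin{proof}
Over a field containing $\sqrt a$ everything is induced. So let $E/k$ be an extension in which $a$ is not a square.

{\bf Step 1.} (Zero-cycles).
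We show that a zero-cycle $\zeta$ of degree $0$ on $S_E$ with $\langle\alpha,\zeta\rangle=0$ is rationally trivial (cf.\ \cite{CT}). Move $\zeta$ off the singular fibres. Its image in $\PP^1$ is the divisor of a function $\varphi\in E(t)$ with $\varphi(\infty)=1$. The assumption means that $(a,\varphi(q))=0$. Since $\Cor_{C/k}\alpha=(a,t)$, we also have $(a,\varphi(0))=0$.

Consider $(a,f,\varphi)\in H^3(E(t),\Z/2\Z)$. Its residues at the zeros of $f$ vanish by the above. At any other finite closed point $p$ the residue is $\ord_p(\varphi)\cdot(a,f(p))$. It vanishes because $\ord_p(\varphi)$ is the degree of a zero-cycle on the conic over $p$. So the symbol is constant. It is zero, since $\varphi$ is a square in the completion at $\infty$.

By \cite[Thm.~12.2]{MS} the vanishing of $(a,f,\varphi)$ implies that $\varphi$ is a reduced norm of the division algebra $(a,f)$. Thus $\varphi$ is a norm from a quadratic splitting field, that is, the norm of a function on a curve mapping to $S_E$. Subtract the divisor of this function from $\zeta$. What remains is a sum of zero-cycles of degree $0$ on fibres, and such cycles on a conic are rationally trivial.

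{\bf Step 2.} (Divisors).
The generic conic of $S_E$ has no rational point. So $\Pic(S_E)$ is generated by the bisection $z=0$ and the components of the singular fibres. All these divisors are negligible.

{\bf Step 3.} (Correspondences).
Apply Step 1 at the generic point of $W$, and then Step 2 at the points of codimension $1$. By localization, $h$ is congruent to a combination of cycles $W'\times S$ with $W'$ of codimension $2$. The projector of $N$ kills these cycles.

The last claim holds because $a$ is a square in $C'\otimes C$.
\end{proof}

\begin{lemma}\label{defP}
There is a decomposition $N\otimes N'=P\oplus Q$ over $k$ with $P_L=0$ and $\id_Q\equiv0$.
\end{lemma}

\begin{proof}
Let $G=\{1,\tau,\sigma,\sigma'\}$ be the Galois group of $L\otimes C$ over $k$, where $\tau,\sigma,\sigma'$ fix $L,C,C'$ respectively. Let $\Pi$ and $\Pi'$ be the geometric Picard lattices of $S$ and $S'$. They are $G$-lattices of rank $6$. Over $L$ both surfaces are blow-ups of $\PP^1$-bundles over $\PP^1$. Hence $N_L$ and $N'_L$ are Tate twists of Artin motives, and
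$$\End((N\otimes N')_L)=\End_\tau(\Pi\otimes\Pi').$$

Let $o$ be one of the two disjoint sections $z=0$, so that $o^2=-2$. Let $l$ be the component of the fibre $t=0$ which meets $o$. The classes $o,\sigma o,l,\sigma l$ span a copy of $\Z[G/\langle\tau\rangle]^2$ of discriminant $-3$. After localization at $2$ it has a unimodular orthogonal complement $\Pi_0$ of rank $2$.

The $\sigma$-invariants of $\Pi\otimes\mathbb{Q}$ are spanned by $o+\sigma o$ and $l+\sigma l$, so $\sigma=-1$ on $\Pi_0$. The element $\tau$ is the reflection in $d=l_q-\tau l_q\in\Pi_0$, where $l_q$ is a component of the fibre $t=q$. Since $d^2=-2$ and $\Pi_0$ is unimodular, $\tau$ acts non-trivially on $\Pi_0/2$. Therefore $\Pi_0$ is induced from the sign character of $\langle\sigma\rangle$. In the same way $\Pi'_0$ is induced from $\langle\sigma'\rangle$, and so $\Pi_0\otimes\Pi'_0$ is free.

It follows that $\Pi\otimes\Pi'\otimes\Z_{(2)}$ is induced from $\langle\tau\rangle$. Thus an odd multiple of the identity of $\Pi\otimes\Pi'$ has the form $h+\sigma h\sigma^{-1}$ with $h\in\End_\tau(\Pi\otimes\Pi')$. So does twice the identity, and hence so does the identity itself. For such an $h$ put $\pi=1-\Tr_{L/k}(h)$. Then $\pi_L=0$ and $\pi(1-\pi)=\Tr_{L/k}(\pi_Lh)=0$. We let $P$ be the image of $\pi$.
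\end{proof}

By the projection formula, an induced morphism with source or target $P$ is zero. In particular $2\cdot\id_P=0$. Moreover, over every extension of $k$, the ring $\End(P)$ is the quotient of $\End(N\otimes N')$ by the induced morphisms.

\begin{prop}\label{nonzero}
The motive $P$ is non-zero.
\end{prop}

\begin{proof}
For $E/k$ let $R_*(E)$ be the Milnor $K$-theory of $E$ modulo the norms from $E\otimes L$, $E\otimes C$ and $E\otimes C'$. Products, norms, residues and specializations pass to these quotients. The ring $R_*(E)$ is killed by $2$, and it is zero if one of $a,c,c'$ is a square in $E$. Let $k_1=\kappa(w,w')((\eps))$ with two variables $w,w'$. We construct a homomorphism $\CH_0(X_{k_1})\to R_2(k_1)$.

{\bf Step 1.} (An invariant of points).
Let $p\in S(E)$ satisfy $\Cor\alpha(p)=0$. We claim that $\alpha(p)=(a,\gamma)$ for some $\gamma\in E^\times$, and that the class $\gamma(p)\in R_1(E)$ of $\gamma$ is well defined.

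Since $L$ splits $\alpha$, we have $\alpha(p)=(a,b)$ with $b\in(E\otimes C)^\times$. By assumption $b\bar b=x^2-ay^2$ with $x,y\in E$, and we may assume $\gamma:=b+\bar b+2x\neq0$. Then $(b+x)^2-ay^2=b\gamma$, which proves existence.

For uniqueness, suppose that $(a,\gamma)$ splits over $E\otimes C$. It then has the form $(c,\gamma_1)$. By the common slot lemma there is $\gamma_2$ with $(a,\gamma)=(a,\gamma_2)=(c,\gamma_2)$. So $\gamma/\gamma_2$ is a norm from $E\otimes L$, and $\gamma_2$ is a norm from $E\otimes C'$.

We define $\gamma'$ for $S'$ in the same way.

{\bf Step 2.} (Points and curves over $k_1$).
We show that $\Cor\alpha(p)=0$ for all $p\in S(E)$ if $E$ is finite over $k_1$ or is the function field of a curve over $k_1$.

First let $E$ have a henselian valuation $v$ which is trivial on $\kappa$ and satisfies $v(\eps)>0$. The class $\Cor\alpha$ is represented both by $(a,t)$ and by $(a,1-c\eps^2(t-1)^{-2})$. If $v(t-1)>0$ at $p$, the second entry of the first symbol is a non-zero square. Otherwise the same holds for the second symbol. This settles the finite extensions of $k_1$.

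The Brauer group of the function field of a curve over a complete discretely valued field injects into the product of the Brauer groups of its completions at all discrete valuations \cite[Thm.~4.3]{CTPS}. In our case such a valuation is non-negative on the ring of integers of $k_1$, since the $1$-units form a divisible group. If it is positive on $\eps$, the previous paragraph applies to the completion. Otherwise it comes from a closed point of the curve, and we apply the previous paragraph to its composite with the $\eps$-adic valuation of the residue field.

{\bf Step 3.} (Reciprocity).
For a closed point $p$ of $X_{k_1}$ put
$$\omega(p)=\Nm_{k_1(p)/k_1}\{\gamma(p),\gamma'(p)\}\in R_2(k_1).$$
Let $D\to X_{k_1}$ be a morphism from a connected smooth projective curve with generic point $\eta$, and let $\varphi\in k_1(D)^\times$. Let $p\in D$ be a closed point with $R_*(k_1(p))\neq0$. Then $a$ is not a square in the field $k_1(p)\otimes C$. As $(a,\gamma(\eta))$ is unramified on $D_C$, a representative of $\gamma(\eta)$ has even order at $p$. After multiplication by a square it is a unit at $p$, and its value represents $\gamma(p)$. The same holds for $\gamma'$.

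So at every closed point $p$ the residue of $\{\varphi,\gamma(\eta),\gamma'(\eta)\}$ equals $\ord_p(\varphi)\{\gamma(p),\gamma'(p)\}$. By the reciprocity law for Milnor $K$-theory, $\omega$ factors through $\CH_0(X_{k_1})$. It clearly vanishes on induced classes.

{\bf Step 4.} (A non-zero value).
Since $f(w^2)$ is a square in $k_1$, there is $p\in S(k_1)$ with $t(p)=w^2$. We have $\gamma(p)=w^2-1$ and $\gamma(s)=1$. Choose $p'\in S'(k_1)$ in the same way using $w'$. The cycle $(p-s)\times(p'-s')$ belongs to $\CH_0((N\otimes N')_{k_1})$, and $\omega$ maps it to $\{w^2-1,w'^2-1\}$. Specializing at $\eps=0$ and taking residues at $w=1$ and $w'=1$, we obtain the non-zero element of $R_0(\kappa)=\Z/2\Z$. Hence the identity of $N\otimes N'$ is not induced, and $P\neq0$.
\end{proof}

\section{Gluing of rational functions}\label{secglue}

\begin{dfn}
A {\it marked curve} over $E\supset k$ is a projective nodal curve $D$ together with a rational function $g$, reduced divisors $\Delta_0,\Delta_\infty$ on $D$, and conjugate reduced divisors $\Delta_q,\Delta_{\bar q}$ on $D_C$. The four divisors are required to be disjoint, to lie in the smooth locus, and to have degrees of the same parity. The function $g$ is required to be invertible outside them, with
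$$\operatorname{div}(g)=\Delta_0+\Delta_q+\Delta_{\bar q}-5\Delta_\infty.$$
A {\it solution} on $D$ is a finite morphism $\psi\colon D\to\PP^1_E$ such that
\begin{enumerate}
\item $g\cdot f(\psi)$ is a norm from $L$ at every generic point of $D$;
\item for some effective negligible divisor $A$ in the smooth locus of $D$, all divisors $\psi^*(\beta)+A-\Delta_\beta$, $\beta\in\Theta$, are effective, negligible and contained in the smooth locus.
\end{enumerate}
A {\it family} of marked curves is a flat projective family in which the $\Delta_\beta$ are finite and \'etale over the base.
\end{dfn}

If $D$ is smooth, condition (1) says that the conic bundle $x^2-ay^2=gz^2$ over $D$ is birational to the pull-back of $S$ along $\psi$. Condition (2) controls the pull-back of $\alpha$.

\begin{prop}\label{glue}
Let $B$ be a smooth geometrically integral variety over a field $K\supset k$. Let $\mathcal{D}\to B$ be a family of geometrically connected marked curves with smooth generic fibre. For $i=0,1$ let $E_i/K$ be an extension in which $a$ is not a square, and let $D_i$ be the fibre over a point of $B(E_i)$. Assume that each $D_i$ has a solution and has smooth irreducible components. Assume also that $D_1$ has a component isomorphic to $\PP^1_{E_1}$, and that $D_0$ has a component isomorphic to $\PP^1_{E_0}$ if $c'$ is a square in $E_0$.

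Then there is a smooth geometrically integral $K$-variety $Z$ dominating $B$ such that $Z(E_0)\neq\emptyset$, $Z(E_1)\neq\emptyset$, and the generic fibre of $\mathcal{D}$ has a solution over $K(Z)$.
\end{prop}

\begin{proof}
We construct smooth morphisms $Z\to H'\to H\to B$ with geometrically irreducible generic fibres. All these varieties are then geometrically integral. The construction depends on two large integers $n$ and $m$, which are fixed in Step 4. We take $n$ of the same parity as $\deg\Delta_\infty$.

{\bf Step 1.} (The functions).
Let $H$ parametrize the triples $(b,W_\infty,\psi)$ of the following kind. Here $b\in B$, and $W_\infty\geq\Delta_\infty$ is an effective divisor of degree $n$ in the smooth locus of $\mathcal{D}_b$ with
$$H^1(\OO(W_\infty-\Delta_0-\Delta_q-\Delta_{\bar q}))=0.$$
Further, $\psi\in H^0(\OO(W_\infty))$. For $\beta=0,q,\bar q$ the zero scheme $W_\beta$ of the section $\psi-\beta$ is required to be finite, to lie in the smooth locus, and to contain $\Delta_\beta$. We allow the $W_\beta$ to have common points.

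The variety $H$ is open in an affine bundle over an open subset of a relative symmetric power of the smooth locus of $\mathcal{D}$. So $H\to B$ has the required properties.

{\bf Step 2.} (The negligible divisors).
Let $H'\to H$ parametrize the decompositions
$$W_\beta-\Delta_\beta=\mathfrak{d}_\beta+\sigma\mathfrak{d}_\beta,\qquad\beta=0,\infty,q,$$
into two disjoint effective divisors of equal degree. Here $\mathfrak{d}_0$ and $\mathfrak{d}_\infty$ are defined after tensoring with $L$, the divisor $\mathfrak{d}_q$ is defined after tensoring with $L\otimes C$, and $\sigma$ is the conjugation of $L$. Put $\mathfrak{d}_{\bar q}=\bar{\mathfrak{d}}_q$. Such decompositions are given by idempotents of finite flat algebras, so $H'\to H$ is \'etale.

Fix a smooth geometric fibre $D$ of $\mathcal{D}$, and let $H_D$ be the corresponding fibre of $H$. Over a general point of $H_D$, a point of $H'$ is a choice of one half of each of the four sets $W_\beta\setminus\Delta_\beta$, $\beta\in\Theta$. So it suffices to show that the monodromy group is the product of the four symmetric groups.

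A point of $H_D$ is a line bundle of degree $n$ with two sections $\ell_0,\ell_\infty$, up to a scalar, such that $\ell_\beta$ vanishes on $\Delta_\beta$ for all $\beta\in\Theta$. Here $\ell_\beta=\ell_0-\beta\ell_\infty$ for finite $\beta$. For large $n$ the Riemann-Roch theorem lets us prescribe the $2$-jets of both sections independently at the marked points and at any two further points.

In particular, for fixed $\beta$, the vanishing of $\ell_\beta$ at two distinct unmarked points imposes two independent linear conditions. The corresponding incidence variety is open in a projective bundle over an open subset of $\Pic^n(D)\times D^2$, so it is irreducible. Hence the monodromy is doubly transitive on $W_\beta\setminus\Delta_\beta$.

Next require $\ell_\beta$ to vanish doubly at an unmarked point $p$. The linear system traced out by $\ell_\beta$ then has base divisor $\Delta_\beta+2p$. For $\beta'\neq\beta$ the one traced out by $\ell_{\beta'}$ has base divisor $\Delta_{\beta'}$. By Bertini's theorem, for a general such pair of sections the only multiple point of the four divisors is the double point $p$ of $W_\beta$. Within $H_D$ we can deform $\ell_\beta$ so that its value at $p$ changes to first order. The local monodromy is then a transposition of $W_\beta\setminus\Delta_\beta$ and is trivial on the other three sets. By double transitivity the conjugates of these transpositions generate the whole product.

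{\bf Step 3.} (The norm equation).
On $\mathcal{D}\times_BH'$ the divisor of $g\cdot f(\psi)$ is $\mathfrak{a}+\sigma\mathfrak{a}$, where
$$\mathfrak{a}=\Delta_0+\Delta_q+\Delta_{\bar q}-4\Delta_\infty+\mathfrak{d}_0+\mathfrak{d}_q+\mathfrak{d}_{\bar q}-3\mathfrak{d}_\infty$$
is a relative Cartier divisor defined over $L$. So the quaternion algebra $(a,g\cdot f(\psi))$ extends to the Azumaya algebra $(\OO\otimes L)\oplus\OO(\mathfrak{a})j$ with $j^2=g\cdot f(\psi)$. Let $\mathcal{P}\to\mathcal{D}\times_BH'$ be the associated smooth conic bundle.

Over a geometric point of $H'$ this bundle is the bundle of lines in a vector bundle $\mathcal{V}$ of rank $2$. Its sections correspond to line subbundles $\mathcal{L}\subset\mathcal{V}$, and the normal bundle of a section has degree $\deg\mathcal{V}-2\deg\mathcal{L}$. Every $\mathcal{L}$ which is sufficiently negative on each component occurs, and the normal bundle then has $H^1=0$. Such sections are unobstructed. Hence the parity of $\deg\mathcal{V}$ is constant on $H'$.

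Take $m$ of this parity. Let $Z\to H'$ parametrize the sections whose normal bundle has degree $m$ and $H^1=0$. This morphism is smooth. For large $m$ its geometric generic fibre is a dense open subset of a projective bundle over a component of the Picard scheme, so it is irreducible. Over $K(Z)$ the function $\psi$ is a solution with $A=0$.

{\bf Step 4.} (The two points).
Let $\psi_i$ be the given solution on $D_i$, with auxiliary divisor $A_i$. We may add to $A_i$ the fibres of $\psi_i$ over general negligible points. So $A_i$ can be made arbitrarily large on every component. Then $W_\beta=\psi_i^*(\beta)+A_i$ defines an $E_i$-point of $H$, for some degree $n_i$.

Negligible points have even degree, so $n_0$, $n_1$ and $\deg\Delta_\infty$ have the same parity. The component $\PP^1$ of $D_1$ has infinitely many negligible points of degree $2$. Thus we can arrange that $n_0=n_1=n$, with $n$ as large as we wish.

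To lift these points to $H'$, choose one of the two points over $L$ above each point of $W_\beta-\Delta_\beta$. The two resulting divisors are conjugate and so have equal degree, except possibly when $\beta=q$ and $c'$ is a square in $E_i$. In that case $E_i\otimes C=E_i\otimes L$, and we have to split the divisor $W_q-\Delta_q$ of even degree over this field into two disjoint parts of equal degree. This is possible once $A_i$ contains sufficiently many simple negligible points of degree $2$ on the component $\PP^1$, which we may assume.

The Brauer group of a nodal curve with smooth components injects into that of its normalization, by Hilbert's Theorem 90 at the nodes. So condition (1) shows that the restriction of $\mathcal{P}$ to $D_i$ comes from a vector bundle defined over $E_i$. As in Step 3, we obtain $E_0$-points of $Z$ for arbitrarily large $m$. Since $D_1$ has a smooth rational point, we obtain $E_1$-points for all large $m$ of the right parity. Choose a common value.
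\end{proof}

We now construct the solutions to which this proposition will be applied. Let
\begin{equation}\label{initial}
K=k(\xi),\qquad E_0=E_1=k((\delta)),
\end{equation}
where $K$ is embedded in $E_i$ by $\xi\mapsto i+\delta$. Put
\begin{gather*}
\mu=1+\frac{4\eps\sqrt c}{4-a},\qquad q_1=(\xi+(1-\xi)\sqrt c)\,\mu,\qquad q_2=-q_1,\\
g(t)=t(t^2-q_1^2)(t^2-\bar q_1^{\,2})\in K[t].
\end{gather*}
The {\it standard line} is $\PP^1_K$ marked by $g$, $\Delta_\infty=\infty$ and $\Delta_q=q_1$. Here and below $\Delta_0$ consists of the remaining zeros of $g$.

\begin{dfn}
An {\it admissible cover} over $E\supset K$ is a morphism $\rho\colon D\to\PP^1_E$ of even degree from a projective nodal curve, \'etale over the zeros and the pole of $g$, together with points $p_1,p_2\in D(E\otimes C)$ lying over $q_1,q_2$. It is marked by $g\circ\rho$, $\Delta_\infty=\rho^*(\infty)$ and $\Delta_q=p_1+p_2$.
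\end{dfn}

Let $\Sigma_0=\Spec(E_0\otimes C)$ and $\Sigma_1=\Spec(E_1\times E_1)$. The $E_i$-scheme $\Sigma_i$ has two points $z_1,z_2$ over $E_i\otimes C$. With $p_j=(q_j,z_j)$, the curve $\PP^1\times\Sigma_i$ is an admissible cover over $E_i$.

\begin{lemma}\label{local}
Both covers $\PP^1\times\Sigma_i$ have solutions. The standard line has solutions over $E_1$ and over $K\otimes C'$.
\end{lemma}

\begin{proof}
The field $C((\delta))$ is henselian for the composite of the $\delta$-adic and the $\eps$-adic valuation. Let $\mathfrak{m}$ be the maximal ideal of this valuation. Let $y,y'\in C[[\delta]]$ have constant terms $\mu,\bar\mu$. Put $h=T(T+y)(T+y')$, and let $n$ be the monic quadratic polynomial with
$$n(y)=h(y)/q,\qquad n(y')=h(y')/\bar q.$$
Modulo $\mathfrak{m}$ we have $y=y'=1$, $h=T(T+1)^2$ and $(q-\bar q)/(y-y')=(4-a)/4$. Hence $n(y)$ reduces to $4$, and $(n(y)-n(y'))/(y-y')$ reduces to $8-(4-a)$. So $n$ reduces to $(T+1)^2+a(T-1)$, which has discriminant $a(a+8)$.

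Write $h-qn=(T-y)n_1$ and $h-\bar qn=(T-y')n_2$. Both $n_1$ and $n_2$ reduce to $(T+1)^2-a$, which has discriminant $4a$. By \eqref{kappa} and Hensel's lemma, $n$, $n_1$ and $n_2$ are norms of linear polynomials over $L$, and their zeros are negligible. Put $\psi=h/n$. Up to effective negligible divisors, the fibres of $\psi$ over $0,\infty,q,\bar q$ are $\{0,-y,-y'\}$, $\infty$, $y$, $y'$. Moreover,
$$f(\psi)=T(T^2-y^2)(T^2-y'^2)\cdot n_1n_2/n^3.$$

For $i=1$ take $T=t$, $y=q_1$ and $y'=\bar q_1$. Then $h$ and $n$ are defined over $E_1$, and $n_2=\bar n_1$. Both $n$ and $n_1\bar n_1$ are norms from $L$ over $E_1(t)$. So $\psi$ is a solution on the standard line, which is the first component of $\PP^1\times\Sigma_1$. Since $(a,-1)=0$, the function $\psi(-t)$ is a solution on the second component.

For $i=0$ the cover is the projective line over $C((\delta))$, marked by $\Delta_q=q_1$ and $\Delta_{\bar q}=\bar q_2$. Take $T=t/\sqrt c$, $y=q_1/\sqrt c$ and $y'=\bar q_2/\sqrt c$. Then $g=c^2\sqrt c\cdot T(T^2-y^2)(T^2-y'^2)$. Since $(a,\sqrt c)=0$, the function $\psi$ is a solution.

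Over $K\otimes C'$ the extensions defined by $C$ and $L$ coincide. So the non-zero roots of $f$ and $g$ are negligible, and $f/t$ and $g/t$ are norms from $L$. Thus $\psi=t$ is a solution on the standard line.
\end{proof}

\section{Failure of the Krull-Schmidt principle}\label{secKS}

Call an extension $E/k$ {\it pointed} if every finitely generated $k$-subalgebra of $E$ has a $k$-point. Since $k$ is complete, the rational points of a smooth connected $k$-variety are dense as soon as there is one, and $k((\delta))$ is pointed \cite[Prop.~1.1]{Pop}. If $E$ is pointed and $B$ is a smooth geometrically integral $E$-variety with a rational point, then $E(B)$ is pointed. Indeed, spread out $B$ and its point over a smooth subalgebra of $E$, and use the density just mentioned.

We start with the triple $(K,E_0,E_1)$ of \eqref{initial}. To {\it enlarge} a triple means to replace it by $(K(B),E_0(B),E_1(B))$, where $B$ is a smooth geometrically integral $K$-variety with points over both $E_i$. After any number of enlargements $K$ is finitely generated over $k$, and $E_0$, $E_1$ are pointed. In particular, none of $a,c,c'$ is a square in these fields.

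Let $Y$ be the standard conic bundle $x^2-ay^2=g(t)z^2$ over $\PP^1_K$. Let $N_Y$ be its reduced motive with respect to the singular point $y_0$ of the fibre $t=0$. The group $\Br(Y_C)$ contains the classes
$$\theta_1=(a,t-q_1),\qquad\theta=(a,t^2-q_1^2).$$

By Proposition~\ref{glue} with $B=\Spec K$ and Lemma~\ref{local}, there is a smooth geometrically integral $K$-variety $Z$ with
\begin{equation}\label{points}
Z(E_1)\neq\emptyset,\qquad Z(K\otimes C')\neq\emptyset,
\end{equation}
such that the standard line has a solution $\psi$ over $K(Z)$. We replace $Z$ by a smooth projective compactification. The solution $\psi$ is covered by a rational map from $Y_{K(Z)}$ to $S_{K(Z)}$. Its graph and the closure of its graph in $Y\times Z\times S$, composed with the projectors, define
$$r_0\colon N_Y\to N\ \text{ over }K(Z),\qquad r\colon N_Y\otimes M(Z)\to N\ \text{ over }K.$$
We call a morphism $u_0\colon N_Y\to N$ over $E\supset K$ {\it good} if $u_0^*\alpha-\theta$ is constant, that is, comes from $\Br(E\otimes C)$.

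\begin{lemma}\label{corr}
\begin{enumerate}
\item Over $K(Z)$ we have $r\equiv r_0\circ\mathrm{pr}$, where $\mathrm{pr}\colon N_Y\otimes M(Z)\to N_Y$ is the projection.
\item If $u_0$ is good over an extension of $K(Z)$, then $(u_0\circ r_0^t)^2\equiv\id_N$.
\item Let $\rho\colon D\to\PP^1_E$ be a smooth admissible cover with a solution $\chi$, where $a$ and $c'$ are not squares in $E$. Let $\widetilde Y$ be a smooth projective model of $Y\times_{\PP^1}D$ with morphisms to $Y$ and $S$ covering $\rho$ and $\chi$. Then the morphism $N_Y\to N$ given by $Y\leftarrow\widetilde Y\to S$ is good.
\item The motive $P$ vanishes over $E_0(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use that a function on $\PP^1$ whose divisor is a norm from a quadratic extension of the constant field is a constant times a norm.

(1) The divisor of $\psi-q$ is $(q_1)-(\infty)$ plus a negligible divisor. So the rational map pulls $\alpha$ back to $\theta_1+(a,\lambda)$ with $\lambda\in(K(Z)\otimes C)^\times$. The projector of $N_Y$ subtracts the restriction to $y_0\times Z$. Hence both $r$ and $r_0\circ\mathrm{pr}$ pull $\alpha$ back to $\theta_1-\theta_1(y_0)$. Apply Lemma~\ref{detect} with $W=Y\times Z$.

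(2) Up to constants, $r_0^t$ acts on Brauer classes as the corestriction from the function field of $Y$ to that of $S$. So it maps $\theta$ to $(a,\Nm_\psi(t^2-q_1^2))$. We have $\psi(q_1)=q$, $\psi(q_2)=0$ and $\psi(\infty)=\infty$, so this norm is a constant multiple of $t(t-q)$. On $S_C$ we have $(a,t(t-q))=\bar\alpha$. Thus $u_0\circ r_0^t$ pulls $\alpha$ back to $\bar\alpha$ plus a constant, and evaluation at $s$ shows that the constant is zero. By conjugation it pulls $\bar\alpha$ back to $\alpha$. So its square fixes $\alpha$, and Lemma~\ref{detect} applies.

(3) Up to a constant, the pull-back of $\alpha$ is $(a,\Nm_\rho(\chi-q))$. The divisor of $\Nm_\rho(\chi-q)$ is $(q_1)+(q_2)-\deg\rho\cdot(\infty)$ plus a norm from $L$. As $\deg\rho$ is even, the claim follows.

(4) Apply (3) to the cover $\PP^1\times\Sigma_0$. The resulting good morphism is a transfer from $E_0\otimes C$. By (2), over $E_0(Z)$ we have $\id_N\equiv\Tr_{C/k}(h)$ for some $h$. Then $\id_{N\otimes N'}\equiv\Tr_{C/k}(h\otimes\id_{N'})\equiv0$, because $\id_{N'}\equiv0$ over $C$ by Lemma~\ref{detect}.
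\end{proof}

The next lemma lifts a good morphism to an auxiliary variety. It is essential that the surface $Y$, and hence $Z$, does not depend on this variety.

\begin{lemma}\label{support}
Let $V$ be a smooth projective geometrically integral $K$-variety with points over $E_1$ and over $E_0\otimes C$. After an enlargement of $(K,E_0,E_1)$ there is a morphism $u\colon N_Y\to N\otimes M(V)$ over $K$ whose projection $u_0\colon N_Y\to N$ is good.
\end{lemma}

\begin{proof}
By assumption we can embed $\Sigma_i$ in $(V\times\PP^1)_{E_i}$. Fix a projective embedding of $V\times\PP^1$. By Bertini's theorem, $\Sigma_i$ lies on a smooth geometrically connected curve $\Gamma_i$, cut out by hypersurfaces of a large degree which is the same for both $i$.

Let $\Sigma_i'$ be the sum of a general hypersurface section of $\Gamma_i$ over $E_i\otimes L$ and its conjugate. This divisor is reduced, negligible and disjoint from $\Sigma_i$. We choose the degrees so that the even number $d=\deg(\Sigma_i+\Sigma'_i)$ is independent of $i$ and exceeds twice the genus of $\Gamma_i$.

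Consider the following data:
\begin{itemize}
\item a smooth complete intersection curve $\Gamma\subset V\times\PP^1$ of the above multidegree;
\item an effective divisor $\Sigma$ of degree $d$ on $\Gamma$;
\item two points $z_1,z_2$ of the Weil restriction of $\Gamma_C$;
\item a section of $\OO(4)\boxtimes\OO(\Sigma)$ on $\PP^1\times\Gamma$ which vanishes at $p_1=(q_1,z_1)$ and $p_2=(q_2,z_2)$.
\end{itemize}
The last requirement consists of four independent linear conditions, since $q_1,q_2,\bar q_1,\bar q_2$ are distinct. So these data form a smooth geometrically integral $K$-variety. Let $B$ be the open subset on which the zero locus $D$ of the section is a nodal curve, \'etale over the zeros and the pole of $g$. We obtain a family of admissible covers over $B$, all of which map to $V$. The line bundle is very ample, so the covers are geometrically connected and the generic one is smooth.

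Let $T_i\subset\PP^1_{E_i}$ consist of two general negligible points of degree $2$. The curve
$$D_i=\bigl(\PP^1\times(\Sigma_i+\Sigma_i')\bigr)\cup(T_i\times\Gamma_i)$$
is the fibre over an $E_i$-point of $B$. We define a solution on it. On $\PP^1\times\Sigma_i$ take the solution of Lemma~\ref{local}, and on $\PP^1\times\Sigma'_i$ take the function $t$. As $T_i$ is general, their values at the nodes are not in $\Theta$. On the components of $T_i\times\Gamma_i$ take any non-constant functions with the same values at the nodes. All points outside $\PP^1\times\Sigma_i$ are negligible, so this is a solution.

By Proposition~\ref{glue}, after an enlargement there is a smooth admissible cover $D$ over $K$ with a solution and a morphism to $V$. The correspondence $Y\leftarrow\widetilde Y\to S\times V$ defines $u$, and $u_0$ is good by Lemma~\ref{corr}(3).
\end{proof}

\begin{thm}\label{main}
There is a field extension $K_\infty/k$ with the following property. For every commutative ring $\Lambda$ in which $2$ is not invertible, the direct summand $P_{K_\infty}\otimes\Lambda$ of the motive of $X_{K_\infty}$ with $\Lambda$-coefficients is non-zero and has no indecomposable direct summand.

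In particular, the Krull-Schmidt principle fails for the motive of $X_{K_\infty}$ with $\Z/2\Z$-coefficients.
\end{thm}

\begin{proof}
The proof consists of four steps. The first three produce a family of projectors on $P$ which joins $0$ and $1$.

{\bf Step 1.} (An endomorphism of $P$).
The above constructions for $S'$, with the same initial triple \eqref{initial}, give $Y'$, $Z'$, $r'$ and $r'_0$. By \eqref{points} the variety $Z'$ has points over $E_1$ and over $K\otimes C$. So we can apply Lemma~\ref{support} to $S$ and $Z'$, and then to $S'$ and $Z$. After two enlargements we have
$$u\colon N_Y\to N\otimes M(Z'),\qquad u'\colon N_{Y'}\to N'\otimes M(Z)$$
with good projections $u_0$ and $u'_0$.

Interchanging the two surface factors in the cycles $r$ and $u'$, we obtain morphisms
$$\tilde r\colon N\otimes M(Z)\to N_Y,\qquad\tilde u'\colon N'\to M(Z)\otimes N_{Y'}.$$
Let $e_1$ be the composite
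\begin{multline*}
N\otimes N'\xrightarrow{1\otimes\tilde u'}N\otimes M(Z)\otimes N_{Y'}\xrightarrow{\tilde r\otimes1}N_Y\otimes N_{Y'}\\
\xrightarrow{u\otimes1}N\otimes M(Z')\otimes N_{Y'}\xrightarrow{1\otimes r'}N\otimes N'.
\end{multline*}
Put $V=Z\times Z'$. Using the diagonals of $Z$ and $Z'$, we can keep a copy of $M(Z)$ and of $M(Z')$ until the end of this composite. Hence $e_1$ factors through $N\otimes N'\otimes M(V)$. By Lemma~\ref{corr}(1), over $K(V)$ we have
$$e_1\equiv(u_0\circ r_0^t)\otimes(u'_0\circ (r'_0)^t)^t.$$
So $e_1^2\equiv1$ over $K(V)$ by Lemma~\ref{corr}(2).

By Lemma~\ref{defP} we may regard $e_1$ as an endomorphism of $P_K$. It factors through $P\otimes M(V)$, and $e_1^2=1$ over $K(V)$.

{\bf Step 2.} (A projector).
Apply Lemma~\ref{rost} to $1-e_1^2$, and put $e=1-(1-e_1^2)^n$. Being a multiple of $e_1$, the morphism $e$ factors through $P\otimes M(V)$. Therefore
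\begin{equation}\label{triangular}
(1-e)\circ h\circ e=0\quad\text{for all }E/K\text{ and all }h\in\End(P_E).
\end{equation}
In particular, $e$ is a projector. Since $V(E_1)\neq\emptyset$, we have $e=1$ over $E_1$. By Lemma~\ref{corr}(4) the identity of $P$ vanishes over $E_0(V)$. Lemma~\ref{rost} then shows that every morphism $P\otimes M(V)\to P$ over $E_0$ is zero. Thus $e=0$ over $E_0$.

{\bf Step 3.} (Two rational points).
Write $K=k(B)$ for a smooth affine geometrically integral $k$-variety $B$, and extend $e$ to a cycle on $X\times X\times B$. The equality $e=i\cdot\id_P$ over $E_i$ holds over some smooth finitely generated $k$-subalgebra of $E_i$ containing $k[B]$. This subalgebra has a $k$-point, since $E_i$ is pointed. We obtain points $b_0,b_1\in B(k)$ at which $e$ specializes to $0$ and to $\id_P$.

{\bf Step 4.} (Splitting every summand).
Put $K_j=k(B^j)$ and $K_\infty=\bigcup_jK_j$. Specialization of the last factor at $b_0$ or at $b_1$ gives two ring homomorphisms
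$$\End(P_{K_{j+1}})\otimes\Lambda\to\End(P_{K_j})\otimes\Lambda.$$
Both are left inverse to the restriction. So all restriction maps in this tower are injective. By Proposition~\ref{nonzero}, $\End(P)$ is a non-zero $\Z/2\Z$-vector space. As $\Lambda/2\Lambda\neq0$, we get $P_{K_\infty}\otimes\Lambda\neq0$.

Let $\pi$ be a non-zero projector of $P_{K_\infty}\otimes\Lambda$. It is defined over some $K_j$. Pull $e$ back to $K_{j+1}$ from the last factor, and put $\pi'=\pi e\pi$. By \eqref{triangular} we have $e\pi e=\pi e$. So $\pi'$ is a projector of the summand defined by $\pi$. Its two specializations are $0$ and $\pi$. Hence $\pi'\neq\pi$ and $\pi'\neq0$, and this summand is decomposable.
\end{proof}

\begin{cor}\label{whole}
With $\Z$- or $\Z/2\Z$-coefficients, the motive of the fourfold $X_{K_\infty}$ has no complete decomposition.
\end{cor}

\begin{proof}
Let $R$ be the endomorphism ring of this motive, $I\subset R$ the ideal of elements which vanish over $K_\infty\otimes L$, and $\pi\in I$ the projector of $P$. The complement of $P$ is a sum of Tate motives, twists of $N$ and $N'$, and $Q$.

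The ideal $I$ meets the endomorphism rings of the Tate motives and of $Q$ trivially, the latter because $\id_Q$ is induced. An element of $I\cap\End(N)$ acts as zero on $\Pi/2$. So it kills the class $\alpha$, which has order at most $2$ in $\Br(S_{K_\infty\otimes C})/\Br(K_\infty\otimes C)=H^1(K_\infty\otimes C,\Pi)$. By Lemma~\ref{detect} this element is induced. By the projection formula $I\cap\End(N)$ has square zero, and the same holds for $N'$.

An ideal is nilpotent if its diagonal blocks with respect to a finite decomposition of $1$ into orthogonal idempotents are nilpotent. Hence $(1-\pi)I(1-\pi)$ is nilpotent. Since it contains $(1-\pi)R\pi R(1-\pi)$, the block $\pi R(1-\pi)R\pi$ is nilpotent as well. So the ideal $J=I\cap R(1-\pi)R$ is nilpotent.

The idempotent $\pi$ is central and non-zero in $R/J$. Suppose that $1$ is a sum of orthogonal primitive idempotents of $R$. They remain primitive in $R/J$, so one of them, say $\pi_1$, satisfies $\pi_1\pi=\pi_1$ modulo $J$. Then $\pi_1\pi\pi_1$ is invertible in $\pi_1R\pi_1$. Thus $\pi_1$ defines an indecomposable direct summand of $P$, contrary to Theorem~\ref{main}.
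\end{proof}

\begin{rem}
The motivic Bass conjecture predicts that Chow groups of varieties over finitely generated fields are finitely generated. If this is so, the endomorphism ring of a motive with finite coefficients is finite over such a field, and is a filtered union of finite rings over any field. Indecomposable motives then have local endomorphism rings, and a complete decomposition is unique whenever it exists. Conjecturally, therefore, non-existence over an infinitely generated field is the only way in which the Krull-Schmidt principle with finite coefficients can fail.
\end{rem}

\end{document}
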